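\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Critical zeros of Epstein zeta functions]{Theta functions, Diophantine approximation and the exact proportion of critical zeros of Epstein zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 \textit{Mathematics Subject Classification.} Primary 11E45, 11M26; Secondary 11F27, 11J13.\\
\textit{Keywords and phrases.} Epstein zeta function, theta transformation, critical line, simple zeros, badly approximable vectors.}

\begin{abstract}
The proportion of zeros on the critical line is determined exactly, and unconditionally, for a family of Epstein zeta functions with characteristics. If the lattice is unimodular of rank $n$ and the characteristic is badly approximable in a rational subspace of dimension $r\leq n-3$, then this proportion is $r/(r+2)$. Almost all of these zeros are simple, and almost all of the others cluster about two further vertical lines. For a sum of four squares with one variable shifted by $\sqrt2$, exactly one third of the zeros are on the critical line. A positive proportion is obtained in every rank for almost all characteristics, and for explicit algebraic ones. Even lattices provide one exception to both results: half of the critical line then carries only finitely many zeros.
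\end{abstract}
\maketitle

\section{Introduction}
Hardy's proof \cite{hardy} that $\zeta(s)$ has infinitely many zeros on the critical line rests on one formula, which writes the Jacobi theta function as an integral involving the Riemann $\Xi$-function. Hardy and Littlewood \cite{hl} showed that there are $\gg T$ such zeros up to height $T$, and Selberg \cite{selberg} obtained a positive proportion. Dixit, Roy and Zaharescu \cite{drz} studied formulas of Hardy's type with an additional parameter $z$, for theta functions and for their analogues among Mordell integrals. They hoped that such formulas would give more information on zeros, and asked what the parameter can tell us about $\zeta(s)$ or its generalizations \cite[Section 7]{drz}.

For $\zeta(s)$ itself, Alp\"oge, with Claude, has since announced a proof of the Riemann hypothesis; see the account by Banks \cite{banks}. We make no use of it. For Dirichlet series which come from theta functions but have no Euler product, the Riemann hypothesis is usually false, and the natural problem is to find the proportion of zeros which do lie on the critical line. We solve this problem for a classical family of such series. The answer turns out to be governed by the arithmetic of $z$.

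In \cite{drz} the elliptic variable of the theta function is rescaled together with the modular variable, so that $z$ appears only in the kernel of the integral. If it is held fixed instead, it passes into the Dirichlet series, and one arrives at the zeta functions with characteristics of Epstein \cite{epstein}.

Write $e(x)=e^{2\pi ix}$. Let $L\subset\R^n$ be a unimodular lattice, that is, a lattice equal to its own dual. It is called \emph{even} if $|v|^2$ is even for all $v\in L$, as for $E_8$, and \emph{odd} otherwise, as for $\Z^n$. Let $\|x\|$ denote the distance from $x\in\R^n$ to $L$. Throughout, $z\in\R^n$ is a vector with $kz\notin L$ for all integers $k\neq0$. For either choice of sign, put
\begin{align}
\theta(\tau)&:=\sum_{v\in L}e\left(\tfrac12\tau|v+z|^2\pm\langle v+\tfrac12z,z\rangle\right)&&(\Im\tau>0),\label{theta}\\
Z(s)&:=\sum_{v\in L}\frac{e\left(\pm\langle v+\frac12z,z\rangle\right)}{|v+z|^{2s}}&&(\Re s>n/2).\label{zeta}
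\end{align}
The function $\xi(s):=\pi^{-s}\Gamma(s)Z(s)$ is entire and satisfies $\xi(s)=\overline{\xi(n/2-\bar s)}$. Thus the critical line is $\Re s=n/4$, and $\Xi(t):=\xi(n/4+it)$ is real for real $t$. The analogue of Hardy's formula states that for $\alpha,\beta>0$ with $\alpha\beta=1$,
\begin{equation}\label{modular}
\alpha^{n/4}\theta(i\alpha)=\beta^{n/4}\,\overline{\theta(i\beta)}=\frac1{2\pi}\int_{-\infty}^{\infty}\Xi(t)\alpha^{-it}\,dt.
\end{equation}

Changing the sign in \eqref{zeta} reflects the zeros in the real axis, so we count only those in the upper half-plane. Let $N(T)$ be the number of zeros of $\xi(s)$ with $0<\Im s\leq T$, and $N_0(T)$ the number of these on the critical line, both with multiplicity. Let $N_0^*(T)$ count the simple zeros among the latter. In all the cases below,
\begin{equation}\label{NT}
N(T)\sim\frac T\pi\log T.
\end{equation}

Most earlier work concerns forms without characteristics. For binary forms, Potter and Titchmarsh \cite{pt} proved the analogue of Hardy's theorem. For integral binary forms, Rezvyakova \cite{rez} obtained a positive proportion, and Bombieri and Hejhal \cite{bh} showed that the proportion is $1$ under the generalized Riemann hypothesis and a hypothesis on the spacing of zeros. In higher rank the opposite happens: Siegel \cite{siegel} showed that a sum of $n\geq12$ squares has only $O(T)$ critical zeros up to height $T$, so that the proportion is $0$. We know of no earlier explicit Epstein zeta function for which the proportion has been shown to exist and to lie strictly between $0$ and $1$.

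Our hypothesis on $z$ is the Diophantine condition
\begin{equation}\label{dioph}
\|kz\|\gg k^{-1/r}\qquad(k=1,2,3,\dots).
\end{equation}
We call the case in which $L$ is even and the sign is $+$ the \emph{exceptional case}. The following is our main result.

\begin{theorem}\label{main}
Let $r$ be an integer with $1\leq r\leq n-3$, and let $W$ be a subspace of dimension $r$ spanned by vectors of $L$. Let $z\in W$ satisfy \eqref{dioph}. Then, outside the exceptional case,
\begin{equation}\label{prop}
\lim_{T\to\infty}\frac{N_0(T)}{N(T)}=\lim_{T\to\infty}\frac{N_0^*(T)}{N(T)}=\frac r{r+2}.
\end{equation}
Moreover, for every sufficiently small $\ve>0$, each of the strips
\begin{equation*}
\left|\Re s-\frac{r+2}4\right|<\ve,\qquad\left|\Re s-\frac{2n-r-2}4\right|<\ve
\end{equation*}
contains $\left(\frac1{r+2}+o(1)\right)N(T)$ of the zeros counted by $N(T)$.
\end{theorem}

For $z\in W$, condition \eqref{dioph} says that the coordinates $z_1,\dots,z_r$ of $z$ in a basis of $W\cap L$ form a badly approximable vector. This holds whenever $1,z_1,\dots,z_r$ is a basis of a real number field \cite[Chapter II]{schmidt}. Hence each of the proportions $\frac13,\frac12,\frac35,\frac23,\dots$ is attained by explicit functions. The simplest example has $L=\Z^4$ and $z=(\sqrt2,0,0,0)$.

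\begin{corollary}\label{third}
Asymptotically, exactly one third of the zeros of
\begin{equation*}
\sum_{m\in\Z^4}\frac{e(m_1\sqrt2)}{\left((m_1+\sqrt2)^2+m_2^2+m_3^2+m_4^2\right)^{s}}
\end{equation*}
lie on its critical line $\Re s=1$, and almost all of these are simple. A second third cluster about $\Re s=\frac34$, and the last third about $\Re s=\frac54$.
\end{corollary}

A typical $z$ satisfies \eqref{dioph} for every real $r<n$. For such $z$ we do not find the exact proportion, but we prove the analogue of Selberg's theorem in every rank.

\begin{theorem}\label{generic}
Let $n\geq1$, and let $z_1,\dots,z_n$ be the coordinates of $z$ in a basis of $L$. Suppose that \eqref{dioph} holds for some real $r>\max(0,n-2)$. Suppose also that, for some $C>0$,
\begin{equation}\label{cubic}
|P(z_1,\dots,z_n)|\gg H^{-C}
\end{equation}
for every non-zero polynomial $P$ of degree at most $3$ with integer coefficients bounded by $H$. Then, outside the exceptional case, $N_0(T)\gg N(T)$ for all large $T$.
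\end{theorem}

Both hypotheses hold for almost all $z$, by the Borel--Cantelli lemma. They also hold for $z_j=p_j^{1/4}$, where the $p_j$ are distinct primes. Indeed, the monomials of degree at most $3$ in these numbers are linearly independent over $\mathbb{Q}$ \cite{bes}, so \eqref{cubic} is Liouville's inequality, and \eqref{dioph} holds for every $r<n$ by Schmidt's theorem \cite[Chapter VI]{schmidt}.

The exceptional case has to be excluded, because even Hardy's theorem fails there.

\begin{theorem}\label{even}
In the exceptional case, $N_0(T)$ is bounded as $T\to\infty$.
\end{theorem}

So for $L=E_8$ and almost every $z$, one half of the critical line carries finitely many zeros, while the other half carries a positive proportion of the zeros in its half-plane.

Like Hardy, we move $i\alpha$ in \eqref{modular} on to a ray at angle $1/T$ from the real axis. Along this ray $\theta$ has a peak near each rational $-d/c$ for which $(d\mp c)z$ is close to a suitable point of $\frac12L$. Marklof \cite{marklof} estimated such peaks in his work on the pair correlation of the numbers $|v+z|^2$, and the threshold $r=n-2$ is the one found by him. Our new observation concerns the range $r<n-2$. There the mean square of $\theta$ is concentrated at distance about $T^{r/(r+2)}$ from the origin, and at the reciprocal distance, and one peak can be separated from all the others. As a result $\Xi(t)$ is, up to a positive factor, the real part of a slowly varying function times a pure oscillation. Its zeros can then be counted through the change of an argument, as in the work of Siegel \cite{siegel} and Levinson \cite{levinson}.

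Section 2 collects the transformation formulas and three lemmas. In Section 3 we study $\theta$ along the ray. Theorem \ref{main} is proved in Section 4, and Theorems \ref{generic} and \ref{even} in Section 5. Section 6 lists what remains open.

\section{The toolbox}
Implied constants, and the positive constants $c_0,c_1,\dots$, may depend on $L$, $z$ and $r$. For $x,y\in\R^n$, Poisson summation gives
\begin{align}\label{poisson}
\vartheta(\tau;x,y)&:=\sum_{v\in L}e\left(\tfrac12\tau|v+x|^2+\langle v+x,y\rangle\right)\nonumber\\
&=(\tau/i)^{-n/2}\sum_{v\in L}e\left(-\frac{|v-y|^2}{2\tau}+\langle v,x\rangle\right).
\end{align}
Since $\theta(\tau)=e(\mp\frac12|z|^2)\vartheta(\tau;z,\pm z)$, this proves the first equality in \eqref{modular}. The continuation of $\xi$, its functional equation and the second equality follow from
\begin{equation}\label{mellin}
\xi(s)=\int_0^\infty\theta(iy)y^{s-1}\,dy.
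\end{equation}

In each of our theorems $Z(s)$ is not identically zero, by Lemma \ref{peak} or by \eqref{twisted} below. If $a_1\lambda_1^{-s}$ is its first non-vanishing term, then $a_1^{-1}\lambda_1^sZ(s)\to1$ exponentially fast as $\Re s\to\infty$. Also $Z(s)$ has polynomial growth in vertical strips, by the Phragm\'en--Lindel\"of principle. The usual arguments \cite[Sections 9.2--9.4]{titch} therefore give \eqref{NT} and
\begin{equation}\label{localN}
N(T+1)-N(T)\ll\log T\qquad(T\geq2).
\end{equation}

As $L$ is unimodular, there is a $\chi\in L$ with $|v|^2\equiv\langle v,\chi\rangle\pmod2$ for all $v\in L$, and $\chi\in2L$ exactly when $L$ is even. For $k\in\Z$, define $\rho(k):=\|kz+\frac12(1-k)\chi\|$. Then
\begin{equation}\label{rho}
\rho(k)\geq\tfrac12\|2kz\|>0\quad(k\neq0),\qquad\rho(0)>0\quad\text{if $L$ is odd}.
\end{equation}

\begin{lemma}\label{transf}
Let $\gamma\in\mathrm{SL}_2(\Z)$ have bottom row $(c,d)$, and let $Y=\Im\gamma\tau\geq\frac12$. Then
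\begin{equation*}
(\Im\tau)^{n/4}|\theta(\tau)|\ll Y^{n/4}e^{-Y\rho(d\mp c)^2}.
\end{equation*}
\end{lemma}
\begin{proof}
The function $\Theta(\tau;x,y):=(\Im\tau)^{n/4}|\vartheta(\tau;x+\frac12\chi,y+\frac12\chi)|$ is $L$-periodic in $x$ and $y$. The definition of $\chi$ and \eqref{poisson} give
\begin{equation*}
\Theta(\tau+1;x,y)=\Theta(\tau;x,x+y),\qquad\Theta(-1/\tau;x,y)=\Theta(\tau;y,-x).
\end{equation*}
Hence $\Theta(\tau;x,y)=\Theta(\gamma\tau;(x,y)\gamma^{-1})$ for all $\gamma$, and the first entry of $(x,y)\gamma^{-1}$ is $dx-cy$. Take $x=z-\frac12\chi$ and $y=\pm z-\frac12\chi$. The vector $x':=dx-cy+\frac12\chi$ then has $\|x'\|=\rho(d\mp c)$, and
\begin{equation*}
(\Im\tau)^{n/4}|\theta(\tau)|\leq Y^{n/4}\sum_{v\in L}e^{-\pi Y|v+x'|^2}\ll Y^{n/4}e^{-Y\|x'\|^2}.\qedhere
\end{equation*}
\end{proof}

The Diophantine input is contained in the next lemma.

\begin{lemma}\label{count}
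\textup{(i)} If \eqref{dioph} holds for a real $r>0$, then for $R,K\geq1$,
\begin{equation*}
\sum_{0<|k|\leq K}e^{-R\rho(k)^2}\ll KR^{-r/2}\exp\left(-c_0RK^{-2/r}\right).
\end{equation*}

\textup{(ii)} If $z$ is as in Theorem \ref{main} and $Q\geq1$, there is an odd positive integer $q\asymp Q$ with $\|qz\|\ll Q^{-1/r}$.
\end{lemma}
\begin{proof}
(i) By \eqref{dioph}, the integers $k$ with $\|2kz\|\leq x$ are $\gg x^{-r}$ apart, and $0$ is one of them. So $O(Kx^r)$ of them satisfy $0<|k|\leq K$. Taking $x=2^jR^{-1/2}$ for $j\geq0$ and using \eqref{rho}, we get $\sum e^{-R\rho(k)^2/2}\ll KR^{-r/2}$. It remains to note that $\rho(k)\gg K^{-1/r}$ in every term.

(ii) The points $\left(j/Q,\,Q^{1/r}(2jz-v)\right)$, with $j\in\Z$ and $v\in W\cap L$, form a lattice in $\R\times W$ whose covolume does not depend on $Q$. By \eqref{dioph}, its non-zero vectors have length $\gg1$. By Minkowski's second theorem, its covering radius is at most a constant $c_1$. Choose a lattice point within $c_1$ of $(c_1+1,-Q^{1/r}z)$, and put $q=2j+1$.
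\end{proof}

For a holomorphic function $\psi$, write $\psi^*(w):=\overline{\psi(\bar w)}$.

\begin{lemma}\label{local}
Let $\mathcal{R}=\{0\leq\Re w\leq\ell,\ |\Im w|\leq\eta_0\}$. Let $\psi_j$ be holomorphic functions converging locally uniformly to $\psi\not\equiv0$ on an open rectangle which contains $\mathcal{R}$ and is symmetric about $\R$. Let $U_j\to\infty$, and put
\begin{equation*}
f_j(w):=e^{iU_jw}\psi_j(w)+e^{-iU_jw}\psi_j^*(w).
\end{equation*}
Then the number of zeros of $f_j$ in $\mathcal{R}$, with multiplicity, and the number of its simple zeros in $[0,\ell]$ are both asymptotic to $\ell U_j/\pi$.
\end{lemma}
\begin{proof}
Let $J\subset[0,\ell]$ be a closed interval free of zeros of $\psi$. On $J$ we have $f_j(x)=2|\psi_j(x)|\cos(U_jx+\arg\psi_j(x))$, and the phase has derivative $U_j+O(1)$. So $f_j$ has $|J|U_j/\pi+O(1)$ simple zeros in $J$. Since $\psi$ has finitely many zeros in $[0,\ell]$, there are at least $(\ell/\pi-o(1))U_j$ simple zeros in $[0,\ell]$.

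For the upper bound, take a slightly larger symmetric rectangle, of width $\ell'>\ell$, with no zero of $\psi$ on its boundary. After moving the vertical sides by $o(1)$, we may assume that $f_j\neq0$ at the two real points of the boundary. On the lower half of the boundary write
\begin{equation*}
f_j=e^{iU_jw}\psi_j\cdot(1+h_j),\qquad h_j=e^{-2iU_jw}\psi_j^*/\psi_j.
\end{equation*}
As $|\psi_j^*/\psi_j|=1$ on the real axis, we have $\log|\psi_j^*/\psi_j|\ll|\Im w|$ on this path, uniformly for large $j$. Hence $|h_j|<1$ except at the end points, and $\arg(1+h_j)$ changes by at most $\pi$. So $\arg f_j$ increases by $\ell'U_j+O(1)$ along the lower half, and by symmetry along the upper half too. The rectangle therefore contains $\ell'U_j/\pi+O(1)$ zeros. Now let $\ell'\to\ell$.
\end{proof}

\section{The theta function along a ray}
Let $T$ be large, and put $\delta=1/T$ and $\phi=\frac\pi2-\delta$. For real $u$, define
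\begin{equation*}
\tau(u):=ie^{u+i\phi}=-e^{u-i\delta},\qquad g(u):=e^{in\phi/4}(\Im\tau(u))^{n/4}\,\theta(\tau(u)).
\end{equation*}
In any closed sector inside the upper half-plane, $\theta$ decays rapidly at $0$ and at $\infty$. We may thus rotate the path in \eqref{mellin} through the angle $\phi$. This gives, for all complex $w$,
\begin{equation}\label{F}
F(w):=(\sin\delta)^{n/4}e^{\phi w}\,\Xi(w)=\int_{-\infty}^\infty g(u)e^{iuw}\,du.
\end{equation}
Since $F$ is real on $\R$, we have $g(-u)=\overline{g(u)}$. By Stirling's formula, for bounded real $\eta$ and $T\leq t\leq2T$,
\begin{equation}\label{stirling}
|F(t-i\eta)|\asymp T^{\eta-1/2}\left|Z\left(\tfrac n4+\eta+it\right)\right|.
\end{equation}

From now on $R$ runs through $1,2,4,8,\dots$. For coprime positive integers $c,d$ with $cd\leq T/R$, let
\begin{equation*}
I_R(c,d):=\left\{u:\ |u-\log(d/c)|\leq(TRcd)^{-1/2}\right\}.
\end{equation*}

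\begin{lemma}\label{major}
If $u\geq\log T$, then $g(u)\ll\exp(-c_2e^u/T)$. If $0\leq u\leq\log T$, then either $g(u)\ll1$, or $u$ lies in an interval $I_R(c,d)$ for which
\begin{equation}\label{majorant}
g(u)\ll R^{n/4}e^{-R\rho(d\mp c)^2}.
\end{equation}
\end{lemma}
\begin{proof}
The first assertion is Lemma \ref{transf} with $\gamma$ the identity. For the second, choose $\gamma$ with $c\geq0$ and $Y=\Im\gamma\tau(u)\geq\sqrt3/2$. If $Y\leq1$, then $g(u)\ll1$. Suppose that $Y>1$. Since
\begin{equation*}
Y=\frac{e^u\sin\delta}{c^2e^{2u}-2cde^u\cos\delta+d^2}
\end{equation*}
and $1\leq e^u\leq T$, both $c$ and $d$ are positive. We can then write
\begin{equation*}
Y=\frac{\sin\delta}{4cd\left(\sinh^2\frac12(u-\log\frac dc)+\sin^2\frac12\delta\right)}.
\end{equation*}
If $R\leq Y<2R$, it follows that $cd\leq T/R$ and $u\in I_R(c,d)$. Lemma \ref{transf} now gives \eqref{majorant}.
\end{proof}

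We use this to estimate the mean square of $g$. Put
\begin{equation*}
\nu:=\frac{n-r-2}2,\qquad E_R(u):=R^{n/2}\sum_{c,d}e^{-R\rho(d\mp c)^2}|I_R(c,d)|,
\end{equation*}
where the sum is over the pairs with $d\mp c\neq0$ for which $I_R(c,d)$ meets $[u,u+1]$. The case $\nu<0$ of the next lemma is a variant of an estimate of Marklof \cite{marklof}.

\begin{lemma}\label{mean}
Assume \eqref{dioph} for a real $r>0$, and let $1\leq X=e^u\leq T$. Then $E_R(u)=0$ unless $R\ll T/X$, and
\begin{equation}\label{ER}
E_R(u)\ll R^\nu\exp\left(-c_3\left(R^{r+1}/(TX)\right)^{1/r}\right).
\end{equation}
Outside the exceptional case,
\begin{equation}\label{meansq}
\int_u^{u+1}|g|^2\ll1+\sum_RE_R(u)\ll
\begin{cases}
1,&\text{if }\nu<0,\\
\min\left(T/X,\,(TX)^{1/(r+1)}\right)^\nu,&\text{if }\nu>0.
\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
The pairs in $E_R(u)$ have $d\asymp cX$. So $c\ll C_R:=(T/(RX))^{1/2}$, which forces $R\ll T/X$, and $|I_R(c,d)|\ll c^{-1}(TRX)^{-1/2}$. For fixed $c$, the integers $k=d\mp c$ are distinct and satisfy $0<|k|\ll cX$. Lemma \ref{count}(i) yields
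\begin{equation*}
E_R(u)\ll R^{n/2}\sum_{c\ll C_R}\frac{cXR^{-r/2}}{c\,(TRX)^{1/2}}\exp\left(-c_3R(C_RX)^{-2/r}\right),
\end{equation*}
and this is \eqref{ER}.

The equation $d\mp c=0$ requires $c=d=1$ and the sign $+$. Outside the exceptional case $L$ is then odd, so $\rho(0)>0$ and the right side of \eqref{majorant} is $O(1)$. The first inequality in \eqref{meansq} thus follows from Lemma \ref{major}, and the second follows on summing \eqref{ER} over $R$.
\end{proof}

We also need a lower bound for the contribution of a single peak.

\begin{lemma}\label{peak}
Let $n\geq3$. There are positive constants $\ve_0,M_0,c_4$ with the following property. Let $a=o(T)$ be a positive integer such that $a|v|^2$ is even for all $v\in L$. Put $q=a\mp1$, and suppose that $\|qz\|^2\leq\ve_0a/T$. Then for fixed $M\geq M_0$, large $T$ and $T\leq t\leq2T$,
\begin{equation*}
\left|\int_{|u-\log a|\leq M/T}g(u)e^{iut}\,du\right|\geq\frac{c_4}T\left(\frac Ta\right)^{n/4}.
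\end{equation*}
The integral of $|g|$ over the same interval is $O(T^{-1}(T/a)^{n/4})$.
\end{lemma}
\begin{proof}
Let $u=\log a+\delta x$ with $|x|\leq M$, and let $\tau'=\tau(u)+a$. Then $\tau'/i\sim a\delta(1+ix)$. Below, $\omega_1$ and $\omega_2$ have modulus $1$ and do not depend on $x$. Since $e(\frac12a|v|^2)=1$, the function $\theta(\tau'-a)$ is a constant of modulus $1$ times $\vartheta(\tau';z,-qz)$. So by \eqref{poisson},
\begin{equation*}
\theta(\tau(u))=\omega_1(\tau'/i)^{-n/2}\sum_{v\in L}e\left(-\frac{|v+qz|^2}{2\tau'}+\langle v,z\rangle\right).
\end{equation*}
The term with $|v+qz|=\|qz\|$ equals $e(\langle v,z\rangle)(1+O(\ve_0))$. All other terms have $|v+qz|\geq\frac12$, and their sum is $o(1)$ because $\Im(-1/\tau')\to\infty$. Hence
\begin{equation*}
g(u)=\omega_2(T/a)^{n/4}(1+ix)^{-n/2}\left(1+O(\ve_0)+o(1)\right).
\end{equation*}
This gives the last assertion. For $y=t/T\in[1,2]$ we have
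\begin{equation*}
\int_{-M}^M\frac{e^{ixy}}{(1+ix)^{n/2}}\,dx=\frac{2\pi y^{n/2-1}e^{-y}}{\Gamma(n/2)}+O\left(M^{1-n/2}\right),
\end{equation*}
and the lower bound follows when $\ve_0$ is small and $M_0$ is large.
\end{proof}

\section{The exact proportion of critical zeros}
In this section the hypotheses of Theorem \ref{main} are in force, so that $\nu\geq\frac12$. Set
\begin{equation*}
b:=\frac r{r+2},\qquad R_0:=T^{1-b}=T^{2b/r},\qquad A:=T^{-1}R_0^{n/4},
\end{equation*}
and note that $TA^2=R_0^\nu$.

Apply Lemma \ref{count}(ii) with $Q=KT^b$, and let $a=q\pm1$. Then $a$ is even and $\|qz\|^2T/a\ll K^{-1-2/r}$. We fix the constant $K$ so large that Lemma \ref{peak} applies. With $U:=\log a$, we have
\begin{equation}\label{U}
U=b\log T+O(1),\qquad\|qz\|\ll q^{-1/r}\asymp R_0^{-1/2},\qquad T^{-1}(T/a)^{n/4}\asymp A.
\end{equation}
The two quantities in the minimum in \eqref{meansq} both equal $R_0$ when $X=T^b$. Lemmas \ref{major} and \ref{mean} therefore show that
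\begin{equation}\label{profile}
\int_u^{u+1}|g|^2\ll TA^2\cdot
\begin{cases}
e^{-\nu(U-u)/(r+1)},&0\leq u\leq U,\\
e^{-\nu(u-U)},&u\geq U.
\end{cases}
\end{equation}

\subsection{Separating one peak from the others}
\begin{lemma}\label{isolate}
For each $\ve>0$ there are $M\geq M_0$ and $\omega\in(0,1)$ such that, for large $T$,
\begin{equation*}
\int_{M/T<|u-U|\leq\omega}|g(u)|^2\,du\leq\ve TA^2.
\end{equation*}
\end{lemma}
\begin{proof}
We apply Lemma \ref{major}. The points with $g(u)\ll1$ contribute $O(1)$, and the intervals $I_R(1,1)$ do not meet the range of integration. By \eqref{ER}, the intervals with $R\leq R_0/M$ contribute $O(M^{-\nu}R_0^\nu)$. If $R>R_0/M$, then $I_R(1,a)$ has centre $U$ and length $O(M^{1/2}/T)$. Fix $M$ so large that the former contribution is at most $\frac13\ve R_0^\nu$ and the latter intervals lie inside $|u-U|\leq M/T$.

Now let $R>R_0/M$ and $(c,d)\neq(1,a)$, and suppose that $I_R(c,d)$ meets $|u-U|\leq\omega$. Then $c^2\ll T/(Ra)\ll M$, and $|\log(d/(ca))|\leq2\omega$ for large $T$. Since $c$ and $d$ are coprime, the integer $m=d-ca$ is non-zero, and $|m|\ll\omega M^{1/2}q$. As $d\mp c=m+cq$, we deduce from \eqref{dioph}, \eqref{rho} and \eqref{U} that
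\begin{equation*}
2\rho(d\mp c)\geq\|2mz\|-2c\|qz\|\geq\left(c_5(\omega M^{1/2})^{-1/r}-c_6M^{1/2}\right)R_0^{-1/2}.
\end{equation*}
So for any given $\Lambda$ we have $R\rho(d\mp c)^2\geq\Lambda$, once $\omega$ is small in terms of $M$ and $\Lambda$. By \eqref{majorant} and \eqref{meansq}, these intervals contribute
\begin{equation*}
\ll e^{-\Lambda}\sum_R\left(E_R(U-1)+E_R(U)\right)\ll e^{-\Lambda}R_0^\nu.
\end{equation*}
Taking $\Lambda$ large completes the proof.
\end{proof}

For real $t$, define the entire functions
\begin{equation*}
B(w):=\int_0^\infty g(u)e^{iuw}\,du,\qquad\psi_t(w):=A^{-1}e^{-iUw}B(t+w).
\end{equation*}
By \eqref{F} we have $F=B+B^*$, that is,
\begin{equation}\label{carrier}
A^{-1}F(t+w)=e^{iUw}\psi_t(w)+e^{-iUw}\psi_t^*(w).
\end{equation}
The next lemma shows that $\psi_t$ is seldom close to the zero function.

\begin{lemma}\label{nonzero}
There is a $c_7>0$ with the following property. For each $\ve>0$ there is an $\ell\geq1$ such that, for large $T$,
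\begin{equation}\label{lower}
\left|\frac1\ell\int_0^\ell\psi_t(x)\,dx\right|\geq c_7
\end{equation}
for all $t\in[T,2T]$ outside a set of measure $O(\ve T)$. The implied constant does not depend on $\ve$.
\end{lemma}
\begin{proof}
With $\kappa(x)=(e^{ix}-1)/(ix)$, the average in \eqref{lower} equals
\begin{equation*}
A^{-1}\int_0^\infty g(u)\,\kappa(\ell(u-U))\,e^{iut}\,du.
\end{equation*}
Take $M$ and $\omega$ from Lemma \ref{isolate}, and fix $\ell\geq1$ with $(\ell\omega)^{-2}\leq\ve$. For $|u-U|\leq M/T$ the factor $\kappa$ is $1+o(1)$. By Lemma \ref{peak} and \eqref{U}, this range contributes at least $2c_7$ in modulus, for a constant $c_7$ and every $t\in[T,2T]$.

Let $S(t)$ be the contribution of the remaining $u$. We have $|\kappa(x)|\leq\min(1,2/|x|)$. So Plancherel's theorem, Lemma \ref{isolate} and \eqref{profile} give
\begin{equation*}
\int_{-\infty}^\infty|S(t)|^2\,dt\ll\ve T+(\ell\omega)^{-2}T\ll\ve T.
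\end{equation*}
Hence $|S(t)|\leq c_7$ outside a set of measure $O(\ve T)$.
\end{proof}

\subsection{Counting the zeros}
\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<\ve<\nu/4$, and take $\ell$ from Lemma \ref{nonzero}. Put $\eta_0=\nu/(8r+8)$ and
\begin{equation*}
\Omega:=\left\{-1<\Re w<\ell+1,\ -\tfrac12(\nu-\ve)<\Im w<2\eta_0\right\},
\end{equation*}
and let $\Omega^-$ be the part of $\Omega$ with $\Im w<0$. By Plancherel's theorem,
\begin{equation}\label{planch}
\int_{-\infty}^\infty|B(t-i\eta)|^2\,dt=2\pi\int_0^\infty|g(u)|^2e^{2\eta u}\,du.
\end{equation}
By \eqref{profile}, this is $O_\ve(TA^2e^{2\eta U})$ for $-2\eta_0\leq\eta\leq\frac12(\nu-\ve)$, and it is $O(TA^2)$ for all $\eta\leq0$. Integrating over $\eta$ and using Chebyshev's inequality, we find a constant $C(\ve)$ such that
\begin{equation}\label{upper}
\iint_\Omega|\psi_t(w)|^2+A^{-2}\iint_{\Omega^-}|B^*(t+w)|^2\leq C(\ve)
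\end{equation}
for all $t$ outside a set of measure $\ve T$. The integrals are with respect to area. Call $t\in[T,2T]$ \emph{good} if \eqref{lower} and \eqref{upper} hold. The other $t$ form a set of measure $O(\ve T)$.

Let $m(t)$ be the number of zeros of $F(t+w)$ with $0\leq\Re w\leq\ell$ and $|\Im w|\leq\frac12\nu-\ve$, and let $m^*(t)$ be the number of these which are real and simple. We claim that, uniformly for good $t$,
\begin{equation}\label{claim}
m(t)\sim m^*(t)\sim\ell U/\pi\qquad(T\to\infty).
\end{equation}
It is enough to prove this along a subsequence of any given sequence of pairs $(T,t)$ with $T\to\infty$ and $t$ good. By \eqref{upper} and Montel's theorem, we may assume that $\psi_t$ converges locally uniformly in $\Omega$ to a function $\psi$. By \eqref{lower}, $\psi\not\equiv0$. In view of \eqref{carrier}, Lemma \ref{local} gives \eqref{claim} for the zeros with $|\Im w|\leq\eta_0$. Next, by \eqref{upper},
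\begin{equation*}
A^{-1}e^{-iUw}F(t+w)=\psi_t(w)+e^{-iUw}A^{-1}B^*(t+w)\longrightarrow\psi(w)
\end{equation*}
locally uniformly in $\Omega^-$. By Hurwitz's theorem, a bounded number of the zeros counted by $m(t)$ have $\Im w\leq-\eta_0$. The same holds for $\Im w\geq\eta_0$, since $F=F^*$. This proves \eqref{claim}.

The point $t-i\eta$ is a zero of $F$ exactly when $\frac n4+\eta+it$ is a zero of $\xi$. So by \eqref{localN}, $m(t)\ll\ell\log T$ for all $t\in[T,2T]$. Integrate $m(t)/\ell$ and $m^*(t)/\ell$ over this interval, and use \eqref{U}. It follows that the number of zeros of $\xi$ with
\begin{equation}\label{middle}
\left|\Re s-\tfrac n4\right|\leq\tfrac12\nu-\ve,\qquad T<\Im s\leq2T,
\end{equation}
and the number $N_0^*(2T)-N_0^*(T)$ are both
\begin{equation*}
\left(b+O(\ve)+o(1)\right)\frac T\pi\log T.
\end{equation*}
The second number does not depend on $\ve$, while the first is at least as large and grows as $\ve$ decreases. Hence, for each fixed $\ve$, both are asymptotic to $b\pi^{-1}T\log T$. Summing over dyadic intervals and using \eqref{NT}, we obtain \eqref{prop}.

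It remains to locate the other zeros. Take $\eta=\frac12(\nu+\ve)$. By Lemma \ref{major} and \eqref{meansq}, the right side of \eqref{planch} is $O_\ve(T^{2\eta})$. The same bound holds with $B^*$ in place of $B$, and so \eqref{stirling} gives
\begin{equation*}
\int_T^{2T}\left|Z\left(\tfrac n4+\eta+it\right)\right|^2dt\ll_\ve T.
\end{equation*}
We apply Littlewood's lemma to $a_1^{-1}\lambda_1^sZ(s)$ and use the concavity of the logarithm, as in \cite[Section 9.15]{titch}. This shows that $O_\ve(T)$ zeros with $T<\Im s\leq2T$ have $\Re s\geq\frac n4+\frac12\nu+\ve$. The zeros are symmetric about the critical line, and a proportion $b$ of them lie in the strip in \eqref{middle}. So each of the strips $|\Re s-\frac n4\pm\frac12\nu|<\ve$ contains a proportion $\frac12(1-b)=1/(r+2)$. These are the strips of the theorem.
\end{proof}

\section{Generic characteristics and even lattices}
The next proof follows the method of Hardy and Littlewood, in the form given in \cite[Section 10.7]{titch}. No mollifier is needed, because \eqref{cubic} makes the mean of $|Z|$ comparable with its root mean square.

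\begin{proof}[Proof of Theorem \ref{generic}]
Here $\nu<0$. By Lemmas \ref{major} and \ref{mean} and Plancherel's theorem, for $0<h\leq1$,
\begin{equation}\label{two}
\int_{-\infty}^\infty F(t)^2\,dt\ll\log T,\qquad\int_{-\infty}^\infty\left|\int_t^{t+h}F\right|^2dt\ll\int_0^\infty|g(u)|^2\min\left(h,\frac1u\right)^2du\ll h.
\end{equation}

Write $Z(s)=\sum_v\epsilon_v\lambda_v^{-s}$, where $\lambda_v=|v+z|^2$ and $|\epsilon_v|=1$. Then $\lambda_v=P_v(z_1,\dots,z_n)$ for a quadratic polynomial $P_v$ with integer coefficients, whose only real zero corresponds to $z=-v$. The polynomial $P_{v_1}P_{v_2}-P_{v_3}P_{v_4}$ has degree at most $3$, and it is non-zero unless $\{v_1,v_2\}=\{v_3,v_4\}$. Let $V=T^{c_8}$ with $c_8$ small. By \eqref{cubic},
\begin{equation}\label{spaced}
\left|\log\frac{\lambda_{v_1}\lambda_{v_2}}{\lambda_{v_3}\lambda_{v_4}}\right|\geq T^{-1/4}\qquad\left(|v_j|\leq3V,\ \{v_1,v_2\}\neq\{v_3,v_4\}\right).
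\end{equation}
Define
\begin{equation*}
D(t):=\sum_{|v|\leq V}\epsilon_v\lambda_v^{-n/4-it},\qquad\Phi(t):=\frac1{\sqrt{\pi T}}\int_{5T/4}^{7T/4}e^{-(t-t_0)^2/T}\,dt_0,
\end{equation*}
and let $S=\sum_{|v|\leq V}\lambda_v^{-n/2}\asymp\log T$. The weight $\Phi$ lies between $0$ and $1$, has integral $T/2$, and is exponentially small outside $[T,2T]$. Its Fourier transform at $x$ is $O(Te^{-Tx^2/4})$. Since $\Phi$ is entire and decays rapidly in horizontal strips, we may shift the first integral below into the half-plane of absolute convergence of $Z$ and integrate term by term. By \eqref{spaced}, including its case $v_2=v_4$, the off-diagonal terms are negligible. Thus
\begin{equation}\label{twisted}
\int_{-\infty}^\infty Z\left(\tfrac n4+it\right)\overline{D(t)}\,\Phi(t)\,dt=\frac{TS}2+O(1),\qquad\int_{-\infty}^\infty|D(t)|^4\Phi(t)\,dt\ll TS^2.
\end{equation}
H\"older's inequality now gives $\int_T^{2T}|Z(\frac n4+it)|^{4/3}\,dt\gg TS^{2/3}$. By \eqref{stirling} and \eqref{two}, the integral of $|Z|^2$ over the same range is $O(TS)$. Since $\int|Z|^{4/3}\leq(\int|Z|)^{2/3}(\int|Z|^2)^{1/3}$, the integral of $|Z|$ is $\gg TS^{1/2}$. Equivalently,
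\begin{equation}\label{one}
\int_T^{2T}|F(t)|\,dt\gg(T\log T)^{1/2}.
\end{equation}

Take $h=K/\log T$, and let $\mathcal{E}$ be the set of $t\in[T-h,2T]$ for which $F$ changes sign in $(t,t+h)$. For the other $t$ we have $\int_t^{t+h}|F|=|\int_t^{t+h}F|$. So by \eqref{two}, \eqref{one} and the Cauchy--Schwarz inequality,
\begin{equation*}
h(T\log T)^{1/2}\ll\int_{T-h}^{2T}\int_t^{t+h}|F(x)|\,dx\,dt\ll h\left(|\mathcal{E}|\log T\right)^{1/2}+(Th)^{1/2}.
\end{equation*}
The last term is $K^{-1/2}$ times the left side. For a large constant $K$ we conclude that $|\mathcal{E}|\gg T$. Hence $F$ has at least $|\mathcal{E}|/h\gg T\log T$ sign changes in $(0,3T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
An even unimodular lattice has rank $n\geq8$. In the exceptional case Lemma \ref{peak} applies with $a=1$ and $q=0$. So for $T\leq t\leq2T$, the range $|u|\leq M/T$ contributes at least $c_4T^{n/4-1}$ in modulus to \eqref{F}.

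We bound the integral of $|g|$ over $u>M/T$ by Lemma \ref{major}. The points not covered by \eqref{majorant} contribute $O(\log T)$. A pair $(c,d)$ contributes
\begin{equation*}
\ll\sum_{R\leq T/(cd)}R^{n/4}e^{-R\rho(d-c)^2}(TRcd)^{-1/2}\ll T^{n/4-1}(cd)^{-n/4}.
\end{equation*}
The series $\sum(cd)^{-n/4}$ converges, and by \eqref{rho} each fixed pair other than $(1,1)$ contributes only $O(1)$. These pairs therefore contribute $o(T^{n/4-1})$ in total. For the pair $(1,1)$, the condition $u>M/T$ forces $R<T/M^2$, so it contributes $O(M^{1-n/2}T^{n/4-1})$. The range $u<-M/T$ is symmetric. If $M$ is a large constant, it follows that $F(t)\neq0$ on $[T,2T]$ for all large $T$.
\end{proof}

\section{Final remarks and open questions}
1. The number $r/(r+2)$ can be read off from the Dirichlet series. When $z\in W$, the numbers $|v+z|^2$ of size $\Lambda$ take about $\Lambda^{r/2}$ well-spaced values in each unit interval, with large multiplicities. At height $T$, the phase $\lambda^{-it}$ distinguishes neighbouring values only if $\Lambda^{1+r/2}\ll T$, that is, if $\Lambda\ll R_0$. One therefore expects the terms with $\Lambda\asymp R_0$ to dominate, and in $\Xi(t)$ they oscillate with frequency $\log(T/R_0)=\frac r{r+2}\log T$. Estimate \eqref{profile} is the rigorous form of this picture.

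2. We have used \eqref{dioph} with a constant, and not with a factor $k^{-\ve}$, both to separate the peak and to obtain a normal family. Schmidt's theorem supplies only the weaker bound for general algebraic vectors.

\smallskip
\textbf{Question 1:} Does Corollary \ref{third} remain true when $\sqrt2$ is replaced by an arbitrary real algebraic irrational number?
\smallskip

3. In Theorem \ref{generic} the bound \eqref{meansq} is the same at all scales $0\leq u\leq\log T$, and our method gives only a lower bound for the proportion. Rice's formula for a Gaussian process with a flat spectrum suggests the value $1/\sqrt3$, but this is only a heuristic. The borderline case $\dim W=n-2$ is covered by neither theorem.

\smallskip
\textbf{Question 2:} Does $N_0(T)/N(T)$ have a limit when $z$ is badly approximable in a rational subspace of dimension $n-2$, $n-1$ or $n$? If so, what is it?

\end{document}
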